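\documentclass[DIV=12]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ab}{[\alpha,\beta]}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\col}{col}

\title{A Carleson theorem for orthogonal expansions associated with matricial Hausdorff moment sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

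\begin{document}
\maketitle

\begin{abstract}
We extend Carleson's theorem on Fourier series to general orthogonal polynomials. Let $\sigma$ be a non-negative Hermitian $q\times q$ measure on a compact interval whose block Hankel matrices are invertible. It is shown that the expansion of every $F\in L^2(\sigma)$ in the orthonormal matrix polynomials converges to $F$ at Lebesgue almost every point at which these polynomials are bounded. Neither smoothness of the density nor an asymptotic formula for the polynomials is required. A more general version admits singular block Hankel matrices. As an application, which also uses a theorem of Poltoratski, we obtain Carleson's theorem for all scalar measures of the Szeg\H o class, that is, whenever the canonical moments differ from those of the arcsine distribution by a square summable sequence.
\end{abstract}

\begin{description}
\item[Keywords:] matricial Hausdorff moment problem, orthogonal matrix polynomials, canonical moments, almost everywhere convergence, Carleson's theorem, Szeg\H o class
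\item[2020 MSC:] 42C10, 44A60, 42C05, 42B20
\end{description}

\section{Introduction}

Fritzsche, Kirstein, and M\"adler \cite{FKM1} constructed a Schur type algorithm for the moment sequences $(s_j)_{j=0}^\infty$ of non-negative Hermitian $q\times q$ measures $\sigma$ on a compact interval $\ab$. The algorithm factorizes the block Hankel matrices $H_n=[s_{j+k}]_{j,k=0}^n$ and shifts the canonical moments, and the arcsine distribution is its distinguished state. In \cite{FKM2} it leads to all solutions of each truncated moment problem. These results concern finite sections. The present paper is about the passage to the limit: does the solution computed from finitely many moments converge \emph{pointwise} to the object to be recovered?

In its linear form, the question goes back to Hausdorff \cite{Hau}, who used Legendre polynomials. Suppose that the moments $m_j=\int y^j\sigma(dy)F(y)$ of an unknown $\C^q$-valued density $F\in L^2(\sigma)$ are given for $0\le j\le n$. The density of least norm with these moments is
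\begin{equation}\label{Sn}
(S_nF)(x)=[I_q,xI_q,\dots,x^nI_q]\,H_n^\dagger\,\col(m_j)_{j=0}^n,
\end{equation}
where $H_n^\dagger$ is the Moore--Penrose inverse. This is the $n$-th partial sum of the expansion of $F$ in the orthonormal polynomials $P_0,P_1,\dots$ of $\sigma$.

For the arcsine distribution, \eqref{Sn} is a partial sum of a cosine series, and its convergence almost everywhere is Carleson's theorem \cite{Car} (see also \cite{Fef,LT}). That theorem was transferred to Jacobi and generalized Jacobi weights by Gilbert \cite{Gil}, Pollard \cite{Pol}, and Badkov \cite{Bad}. Such transfers rely on a precise comparison of $P_n$ with the trigonometric system, and hence on regularity of the weight. For rough weights one has the Rademacher--Menshov theorem, which costs a logarithm, and results on Ces\`aro means, such as those of M\'at\'e and Nevai \cite{MN} for the Szeg\H o class (see the survey \cite{Nev}). The recent work \cite{BD,Polt,BN} around the nonlinear Carleson conjecture concerns the size and the asymptotics of the orthogonal functions themselves, not the expansion of an arbitrary $F$.

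We prove that, if all $H_n$ are invertible, then for every $F\in L^2(\sigma)$
\[
(S_nF)(x)\to F(x)\quad\text{for almost every $x$ such that }\sup_n\|P_n(x)\|<\infty .
\]
To the best of our knowledge, this is new even for $q=1$ and polynomials that are uniformly bounded on an interval. Orthogonality and boundedness alone do not explain it, since there are uniformly bounded orthonormal systems with almost everywhere divergent $L^2$-expansions (see \cite{KS}). Moreover, Denisov \cite{Den} has shown that the one-sided expansions attached to Krein systems can diverge on a set of positive measure.

The architecture of the proof is that of Fefferman \cite{Fef} (see \cite{ZK,BDJST} for later forms): one sorts by density, forms trees, and removes logarithmically many layers to make the trees almost orthogonal. In those works the oscillation comes from explicit unimodular phases, which are not available here. We use instead that the degree operator has a bounded commutator with multiplication by $x$. Fefferman's counting argument for the selection of trees is replaced by a random choice, modeled on the isolation argument of Valiant and Vazirani \cite{VV}.

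The material is arranged as follows. Section~\ref{S2} introduces the expansions and the notion of a regular point. Section~\ref{S3} contains estimates for localized Christoffel--Darboux kernels, and Section~\ref{S4} treats dense pairs and trees. In Section~\ref{S5} we obtain a maximal inequality and our main result, Theorem~\ref{main}, in which singular $H_n$ are allowed. The statement displayed above is derived from it in Section~\ref{S6} (Theorem~\ref{bounded}). Section~\ref{S7} deals with the scalar Szeg\H o class (Theorem~\ref{szego}); only there do we use Poltoratski's theorem \cite{Polt}. Some tools from real analysis are collected in Appendix~\ref{SA}.

\section{Orthogonal expansions associated with matrix measures on $\ab$}\label{S2}

We write $|E|$ for the Lebesgue measure of $E\subseteq\R$ and put $B(x,r)=(x-r,x+r)$. Unless another measure is named, ``almost every'' refers to Lebesgue measure. The Euclidean norm in $\C^q$ is also denoted by $|\cdot|$.

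Let $\sigma$ be a non-negative Hermitian $q\times q$ measure on $\ab$ with Lebesgue density $\sigma'$. It may have a singular part. Put $\tau=\tr\sigma$ and $W=d\sigma/d\tau$. The space $L^2(\sigma)$ consists of the $\C^q$-valued Borel functions $F$ with $\|F\|^2=\int F^*WF\,d\tau<\infty$, modulo those of norm zero. Vector polynomials are dense in it, and
\begin{equation}\label{acpart}
\int|\sigma'(x)^{1/2}F(x)|^2\,dx\le\|F\|^2 .
\end{equation}
The map $F\mapsto W^{1/2}F$ identifies $L^2(\sigma)$ with a closed subspace $\cH$ of $L^2(\tau;\C^q)$. We write $\ip{f}{h}=\int h^*f\,d\tau$ and denote by $J$ the operator of multiplication by the variable in $\cH$.

\begin{nota}
Let $\cH_n\subseteq\cH$ correspond to the polynomials of degree at most $n$, let $\cH_{-1}=\{0\}$, and let $\Pi_n$ be the orthogonal projection onto $\cH_n\ominus\cH_{n-1}$. This space has dimension at most $q$. Choose a $q\times q$ matrix polynomial $P_n$ of degree at most $n$ whose non-zero columns represent an orthonormal basis of it. Put
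\[
u_n=W^{1/2}P_n,\qquad v_n=(\sigma')^{1/2}P_n,\qquad
A_n=\int y\,u_{n+1}^*u_n\,d\tau,\qquad B_n=\int y\,u_n^*u_n\,d\tau .
\]
\end{nota}

If all $H_n$ are invertible, the $P_n$ are the usual orthonormal matrix polynomials. In any case, \eqref{Sn} represents the orthogonal projection of $f=W^{1/2}F$ onto $\cH_n$. By \eqref{acpart}, therefore,
\begin{equation}\label{partial}
\sigma'(x)^{1/2}(S_nF)(x)=\sum_{j=0}^nv_j(x)\int u_j^*f\,d\tau\quad\text{for almost every }x.
\end{equation}
Since $\Pi_mJ\Pi_n=0$ for $|m-n|>1$, the recurrence
\begin{equation}\label{rec}
xP_n(x)=P_{n+1}(x)A_n+P_n(x)B_n+P_{n-1}(x)A_{n-1}^*,\qquad P_{-1}=0,
\end{equation}
holds modulo polynomials of norm zero. It yields the Christoffel--Darboux formula
\begin{equation}\label{CD}
(x-y)\sum_{j=0}^nv_j(x)u_j(y)^*=v_{n+1}(x)A_nu_n(y)^*-v_n(x)A_n^*u_{n+1}(y)^*
\end{equation}
for almost every $x$ and $\tau$-almost every $y$.

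\begin{defn}
Let $\lambda_n$ be the measure $\tr(u_n^*u_n)\,d\tau$. For $\kappa\ge1$, let $\cR_\kappa$ be the set of all $x\in\ab$ such that $\lambda_n(B(x,r))\le\kappa r$ for all $n\ge0$ and all $r>0$. The points of $\cR=\bigcup_{\kappa\ge1}\cR_\kappa$ are called \emph{regular}.
\end{defn}

\begin{rem}\label{Rreg}
The set $\cR_\kappa$ is compact. Covering by intervals with overlap at most two shows that $\lambda_n(E)\le\kappa|E|$ for all Borel sets $E\subseteq\cR_\kappa$. In particular, $\tr(v_n^*v_n)=\lambda_n'\le\kappa$ almost everywhere on $\cR_\kappa$.
\end{rem}

Convergence and regularity are unaffected by an affine change of the variable. In Sections~\ref{S3}--\ref{S6} and in the appendix, all proofs are carried out for $\ab=[0,\frac12]$. Then $\|J\|\le\frac12$ and $\|A_n\|\le\frac12$.

\section{Some estimates for localized Christoffel--Darboux kernels}\label{S3}

Fix $\kappa$ with $|\cR_\kappa|>0$. Let $G$ be a Borel subset of $\cR_\kappa$ of full measure on which \eqref{CD} and $\tr(v_n^*v_n)\le\kappa$ hold for all $n$. Fix integers $S,N_0\ge0$ and Borel functions
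\[
N\colon G\to\{0,\dots,N_0\},\qquad g\colon G\to\C^q\quad\text{with }|g|\le1 .
\]
In Sections~\ref{S3}--\ref{S5} and in the appendix, the constants implied by $\lesssim$ depend only on $q$ and $\kappa$.

\begin{nota}
Fix a smooth even function $\eta$ with $0\le\eta\le1$, $\eta(t)=1$ for $|t|\le\frac12$, and $\eta(t)=0$ for $|t|\ge1$. Put $\psi_s(t)=\eta(2^st)-\eta(2^{s+1}t)$ and $\varphi_s(t)=\psi_s(t)/t$. For $x\in G$, $0\le s\le S$, and $0\le\xi\le N_0$, define $k^\xi_{x,s}\in\cH$ by
\[
k^\xi_{x,s}(y)=\psi_s(x-y)\sum_{j=0}^\xi u_j(y)v_j(x)^*g(x),\qquad\text{and put }k_{x,s}=k^{N(x)}_{x,s}.
\]
For a Borel set $\cS\subseteq G\times\{0,\dots,S\}$, let
\[
X(\cS)=\sum_s\int_{\{x:(x,s)\in\cS\}}k_{x,s}\,dx .
\]
\end{nota}

The function $k^\xi_{x,s}$ vanishes outside $B(x,2^{-s})$. By \eqref{CD},
\begin{equation}\label{kform}
k^\xi_{x,s}(y)=\varphi_s(x-y)\bigl(u_\xi(y)a+u_{\xi+1}(y)b\bigr),
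\end{equation}
where the vectors $a,b\in\C^q$ depend only on $x$ and $\xi$, and $|a|+|b|\lesssim1$.

\begin{nota}
For $f\in\cH$, $x\in\R$, and $s\ge0$, put
\[
\cA_sf(x)=\Bigl(\int\frac{2^s|f(y)|^2}{1+4^s(x-y)^2}\,\tau(dy)\Bigr)^{1/2},\qquad
\cM f(x)=\sup_{s\ge0}\cA_sf(x).
\]
Let $D=\sum_n\min\{n,N_0+1\}\Pi_n$ be the truncated degree operator.
\end{nota}

\begin{rem}\label{RA}
We have $\|\cA_sf\|_{L^2(\R)}^2=\pi\|f\|^2$, and $\cA_sf(x)\lesssim\cA_sf(x')$ if $|x-x'|\le2^{-s}$. Decomposition into dyadic annuli gives $\cA_s(u_nc)(x)\lesssim|c|$ for all $x\in\cR_\kappa$, $n\ge0$, and $c\in\C^q$.
\end{rem}

\begin{rem}\label{RD}
The operator $D$ is bounded and self-adjoint. Since $J$ is block tridiagonal, $\|[D,J]\|\le1$, and hence $\|[D,e^{itJ}]\|\le|t|$ for real $t$. For $f,f'\in\cH$ and real $\xi,\xi'$,
\begin{equation}\label{comm}
(\xi'-\xi)\ip{f}{f'}=\ip{(D-\xi)f}{f'}-\ip{f}{(D-\xi')f'}.
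\end{equation}
This identity will take the place of integration by parts.
\end{rem}

\begin{lem}\label{Lk}
Let $x\in G$, $f\in\cH$, and $|\xi-N(x)|\le2^s$. Then $\|k_{x,s}\|\lesssim2^{s/2}$,
\[
|\ip{f}{k_{x,s}}|\lesssim\cA_sf(x),\qquad\text{and}\qquad
|\ip{f}{(D-\xi)k_{x,s}}|\lesssim2^s\cA_sf(x).
\]
\end{lem}

\begin{proof}
Put $Y=2^s(J-x)$ and $R=(1+iY)^{-1}$. Then $\|Rf\|=\|R^*f\|=2^{-s/2}\cA_sf(x)$. By \eqref{kform}, we have $k_{x,s}=2^s\chi_0(Y)e$, where $\chi_0(t)=\varphi_0(-t)$ and $e=u_{N(x)}a+u_{N(x)+1}b$. The vector $(D-\xi)e$ has the same form as $e$, with coefficients of size $O(2^s)$. So Remark~\ref{RA} gives
\[
\|Re\|\lesssim2^{-s/2},\qquad\|R(D-\xi)e\|\lesssim2^{s/2}.
\]
Put $\chi_j(t)=(1+it)^j\chi_0(t)$ for $j=1,2$. Fourier inversion and Remark~\ref{RD} yield $\|[D,\chi_j(Y)]\|\lesssim2^s$. Moreover, $[D,R]=-i2^sR[D,J]R$. Now $R^{-1}k_{x,s}=2^s\chi_2(Y)Re$, and
\[
(D-\xi)\chi_2(Y)Re=[D,\chi_2(Y)]Re+\chi_2(Y)[D,R]e+\chi_2(Y)R(D-\xi)e .
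\]
It follows that $\|k_{x,s}\|\le\|R^{-1}k_{x,s}\|\lesssim2^{s/2}$ and $\|(D-\xi)R^{-1}k_{x,s}\|\lesssim2^{3s/2}$. Because $\|[D,R^{-1}]\|\le2^s$, also $\|R^{-1}(D-\xi)k_{x,s}\|\lesssim2^{3s/2}$. It remains to use $|\ip{f}{h}|\le\|R^*f\|\,\|R^{-1}h\|$.
\end{proof}

\begin{lem}\label{Lpair}
Let $x,x'\in G$ and $s\le s'$. Then
\[
|\ip{k_{x,s}}{k_{x',s'}}|\lesssim\frac{2^s}{1+2^{-s'}|N(x)-N(x')|},
\]
and the left-hand side vanishes if $|x-x'|\ge2^{1-s}$.
\end{lem}

\begin{proof}
By \eqref{kform} and Remark~\ref{RA}, applied at $x'$, we have $\cA_{s'}k_{x,s}(x')\lesssim2^s$. Lemma~\ref{Lk} thus bounds the inner product by $O(2^s)$. Furthermore, $\cA_sk_{x',s'}(x)\le2^{s/2}\|k_{x',s'}\|\lesssim2^{s'}$. Hence \eqref{comm}, with $\xi=N(x)$ and $\xi'=N(x')$, and Lemma~\ref{Lk} give
\[
|N(x)-N(x')|\,|\ip{k_{x,s}}{k_{x',s'}}|\lesssim2^{s+s'} .
\]
The last assertion follows by comparing supports.
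\end{proof}

\section{Dense pairs and trees}\label{S4}

By a dyadic interval we mean a half-open dyadic subinterval of $[0,1)$ of length at least $2^{-S}$.

\begin{defn}
For a dyadic interval $I$ and $\xi\in\{0,\dots,N_0\}$, let
\[
E(I,\xi)=\{x\in G\cap I:|N(x)-\xi|\le1/|I|\}.
\]
Given an integer $\nu\ge0$, the pair $(I,\xi)$ is called \emph{$\nu$-dense} if $|E(I,\xi)|\ge2^{-\nu}|I|$. For $x\in G$, let $d_\nu(x)$ be the least $s\in\{0,\dots,S\}$ for which there is a $\nu$-dense pair $(I,\xi)$ with
\[
x\in I,\qquad|I|\ge2^{-s},\qquad|\xi-N(x)|\le2^{\nu+s}.
\]
If there is no such $s$, let $d_\nu(x)=S+1$. Put $d_{-1}(x)=S+1$ and
\[
\cS_\nu=\{(x,s):d_\nu(x)\le s<d_{\nu-1}(x)\}.
\]
\end{defn}

\begin{rem}\label{Rlevels}
The number $d_\nu(x)$ is non-increasing in $\nu$. Since $N$ takes finitely many values, $d_\nu=0$ almost everywhere on $G$ for large $\nu$. Thus, up to a null set, finitely many of the $\cS_\nu$ partition $G\times\{0,\dots,S\}$.
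\end{rem}

\begin{lem}\label{Ldens}
Let $E\subseteq G$ be a Borel set and let $s(\cdot)$ be a function on $E$ with $(x,s(x))\in\cS_\nu$. Let $\xi\in\R$ and $\Lambda\ge1$, and suppose that $|N(x)-\xi|\le\Lambda2^{s(x)}$ on $E$. Then $E$ is covered by disjoint dyadic intervals $I$ meeting $E$ such that
\[
|E\cap I|\lesssim\Lambda2^{-\nu}|I|\qquad\text{and}\qquad|I|\le2^{-s(x)}\text{ for all }x\in E\cap I .
\]
\end{lem}

\begin{proof}
Let $I(x)$ be the dyadic interval of length $2^{-s(x)}$ containing $x$. Take the maximal dyadic intervals $I$ that meet $E$ and contain no $I(x)$, $x\in E$, as a proper subset. They cover $E$, and $I\subseteq I(x)$ for $x\in E\cap I$. The density bound is trivial if $\Lambda>2^{\nu-2}$, so let $\Lambda\le2^{\nu-2}$.

Let $\hat I$ be the dyadic parent of $I$, or $\hat I=I$ if $I=[0,1)$. In either case there is an $x_0\in E\cap\hat I$ with $2^{-s(x_0)}\le|I|$. For $x\in E\cap I$, we have $|N(x)-\xi|\le\Lambda/|I|$. Therefore
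\[
|N(x)-N(x_0)|\le2\Lambda2^{s(x_0)}\le2^{\nu-1+s(x_0)}.
\]
Because $s(x_0)<d_{\nu-1}(x_0)$, the pair $(\hat I,N(x))$ is not $(\nu-1)$-dense. Finally, $E\cap I$ is covered by $O(\Lambda)$ of the sets $E(\hat I,N(x))$ with $x\in E\cap I$.
\end{proof}

\begin{lem}\label{Lsingle}
If a Borel set $\cS\subseteq\cS_\nu$ contains at most one point $(x,s(x))$ for each $x$, then $\|X(\cS)\|^2\lesssim(\nu+1)2^{-\nu}$.
\end{lem}

\begin{proof}
By symmetry, it suffices to bound, for fixed $x$, the integral of $|\ip{k_{x,s(x)}}{k_{x',s(x')}}|$ over those $x'$ with $s(x')\ge s(x)$ and $|x-x'|<2^{1-s(x)}$. Among these points, let $E_i$ consist of those with $|N(x')-N(x)|\le2^{i+s(x')}$. The intervals that Lemma~\ref{Ldens} provides for $E_i$ lie in $B(x,3\cdot2^{-s(x)})$. Hence $|E_i|\lesssim2^{i-\nu-s(x)}$. By Lemma~\ref{Lpair}, the integral is
\[
\lesssim2^{s(x)}\sum_{i=0}^\nu2^{-i}|E_i|+2^{-\nu}\lesssim(\nu+1)2^{-\nu}.\qedhere
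\]
\end{proof}

\begin{defn}
Let $I\subset\R$ be a bounded interval and $\xi\in\{0,\dots,N_0\}$. A Borel set $\cS\subseteq\cS_\nu$ is called a \emph{tree with top $(I,\xi)$} if each fiber $\{s:(x,s)\in\cS\}$ consists of consecutive integers and
\[
x\in I,\qquad2^{-s}\le|I|,\qquad|N(x)-\xi|\le2^s\qquad\text{for all }(x,s)\in\cS .
\]
Its \emph{base} is the set of all $x$ with a non-empty fiber.
\end{defn}

\begin{prop}\label{Ptree}
If $\cS\subseteq\cS_\nu$ is a tree with top $(I,\xi)$, then $\|X(\cS)\|\lesssim2^{-\nu}|I|^{1/2}$.
\end{prop}

\begin{proof}
Let $f\in\cH$. Let $x$ be in the base $E$, with fiber $\{a(x),\dots,b(x)\}$. The difference $k_{x,s}-k^\xi_{x,s}$ involves at most $2^{a(x)}$ indices $j$. For each of them, $\lambda_j(B(x,2^{-s}))\le\kappa2^{-s}$. The Cauchy--Schwarz inequality therefore gives
\[
|\ip{f}{k_{x,s}-k_{x,s}^\xi}|\lesssim2^{a(x)-s}\cA_sf(x).
\]
In view of \eqref{kform}, the sum of $\ip{f}{k^\xi_{x,s}}$ over the fiber is estimated by Lemma~\ref{Ltwo}, with $n=\xi$ and $n=\xi+1$. Together with Remark~\ref{RA}, this yields a function $\Psi\ge0$ with $\|\Psi\|_{L^2(\R)}\lesssim\|f\|$ such that
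\[
\Bigl|\sum_{s=a(x)}^{b(x)}\ip{f}{k_{x,s}}\Bigr|\lesssim\Psi(x')+\cM f(x')\qquad\text{whenever }|x-x'|\le2^{-b(x)}.
\]
Apply Lemma~\ref{Ldens} with $s(x)=b(x)$ and $\Lambda=1$. The resulting intervals $Q$ lie in the concentric triple $3I$. By Remark~\ref{Rmax},
\[
|\ip{f}{X(\cS)}|\lesssim\sum_Q2^{-\nu}|Q|\inf_Q(\Psi+\cM f)
\le2^{-\nu}\int_{3I}(\Psi+\cM f)\,dx\lesssim2^{-\nu}|I|^{1/2}\|f\|.\qedhere
\]
\end{proof}

\begin{prop}\label{Ptwo}
Let $\cS,\cS'\subseteq\cS_\nu$ be trees with tops $(I,\xi)$ and $(I',\xi')$, let $E'$ be the base of $\cS'$, and let $0<r\le|I'|$. Suppose that, for all $(x',s')\in\cS'$:
\begin{enumerate}
\item[(i)] $2^{-s'}\ge r$ and $B(x',2^{-s'})\subseteq I'$;
\item[(ii)] $B(x,2^{-s})\cap B(x',2^{-s'})=\emptyset$ for all $(x,s)\in\cS$ with $2^{-s}<r$.
\end{enumerate}
Then $X=X(\cS)$ and $X'=X(\cS')$ satisfy
\[
|\xi-\xi'|\,|\ip{X}{X'}|\lesssim\frac1r\Bigl(|I'|+\int_{E'}\cM X\,dx\Bigr).
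\]
\end{prop}

\begin{proof}
Let $\cS^\circ$ consist of all $(x,s)\in\cS$ with $2^{-s}\ge r$ and $\dist(x,I')\le2^{1-s}$, and put $X^\circ=X(\cS^\circ)$. By (i) and (ii), $\ip{X}{X'}=\ip{X^\circ}{X'}$. We estimate the two terms in \eqref{comm}.

For given $s$, the points $x$ with $(x,s)\in\cS^\circ$ fill a set of measure at most $|I'|+2^{2-s}$. Lemma~\ref{Lk}, Remark~\ref{RA}, and Proposition~\ref{Ptree} thus give
\[
|\ip{(D-\xi)X^\circ}{X'}|\lesssim\sum_{2^s\le1/r}2^s\bigl(|I'|+2^{-s}\bigr)^{1/2}\|X'\|\lesssim\frac{|I'|}r .
\]

For the second term, let $x'\in I'$ and $\rho\ge r$. Suppose that $(x,s)\in\cS\setminus\cS^\circ$ and that $B(x,2^{-s})$ meets $B(x',\rho)$. Then either $2^{-s}<r$ or $2^{1-s}<|x-x'|<\rho+2^{-s}$. In both cases, $2^{-s}\le\rho$ and $x\in B(x',2\rho)$. The points of $\cS\setminus\cS^\circ$ with these two properties form a tree with top $(B(x',2\rho),\xi)$, because each of their fibers is a final segment of a fiber of $\cS$. Proposition~\ref{Ptree} shows that
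\[
\int_{B(x',\rho)}|X-X^\circ|^2\,d\tau\lesssim\rho\qquad\text{for all }\rho\ge r.
\]
Consequently, $\cA_{s'}X^\circ(x')\lesssim\cM X(x')+1$ whenever $2^{-s'}\ge r$. By Lemma~\ref{Lk},
\[
|\ip{X^\circ}{(D-\xi')X'}|\lesssim\sum_{2^{s'}\le1/r}2^{s'}\int_{E'}(\cM X+1)\,dx .
\]
Since $E'\subseteq I'$, the assertion follows.
\end{proof}

\section{Convergence at regular points}\label{S5}

The next result is the key step.

\begin{prop}\label{Plevel}
For all integers $\nu\ge0$ and $m\ge2$, there is a Borel set $Z_\nu$ with $|Z_\nu|\le2^{2-\nu-m}$ such that, for every Borel set $G'\subseteq G\setminus Z_\nu$,
\[
\bigl\|X(\{(x,s)\in\cS_\nu:x\in G'\})\bigr\|\lesssim(\nu+m)^3(\nu+1)^{1/2}2^{-\nu/2}.
\]
\end{prop}

\begin{proof}
Put $\ell=2\nu+m$, $K=2^\ell$, and $L=2\ell$.

\emph{Step 1: Tops.} Run through the $\nu$-dense pairs $(I,\xi)$ in order of decreasing $|I|$. Retain a pair if $E(I,\xi)$ is disjoint from the sets belonging to the pairs retained before. Let $\cT$ be the family of retained pairs $t=(I_t,\xi_t)$. By disjointness,
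\begin{equation}\label{pack}
\sum_{t\in\cT:\,I_t\subseteq I}|I_t|\le2^\nu|I|\qquad\text{for every dyadic interval }I.
\end{equation}
For each $\nu$-dense pair $(I,\xi)$, there is a $t\in\cT$ with $I_t\supseteq I$ and $|\xi_t-\xi|\le2/|I|$. Hence the set
\[
\cT(x,s)=\{t\in\cT:x\in I_t,\ |I_t|\ge2^{-s},\ |\xi_t-N(x)|\le2^{\nu+2+s}\}
\]
is non-empty for $(x,s)\in\cS_\nu$. It increases with $s$.

We put into $Z_\nu$ all points lying in $I_t$ for more than $K$ indices $t$. We also put into it, for each $t$, all points of $I_t$ within distance $|I_t|/K$ of an endpoint. By \eqref{pack}, these points have total measure at most $3\cdot2^\nu/K$.

\emph{Step 2: Random subfamilies.} For each $i\in\{1,\dots,\ell+1\}$, choose $11\ell$ random subfamilies of $\cT$, each of which contains each $t$ with probability $2^{-i}$, all choices being independent. Call these subfamilies $\cT_c$. There are $O(\ell^2)$ indices $c$.

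Consider a subset of $\cT$ with $n$ elements, where $1\le n\le K$, and let $2^{i-1}\le n<2^i$. A subfamily with parameter $i$ meets it in exactly one element with probability $n2^{-i}(1-2^{-i})^{n-1}\ge\frac18$. So the probability that no $\cT_c$ does so is at most $(7/8)^{11\ell}<K^{-2}$.

For an $x$ not yet excluded, there are at most $K$ different non-empty sets $\cT(x,s)$. By Fubini's theorem, we can fix the $\cT_c$ so that, outside a set of $x$ of measure at most $1/K$, each of them meets some $\cT_c$ in exactly one element. Adding this set to $Z_\nu$, we have $|Z_\nu|\le4\cdot2^\nu/K=2^{2-\nu-m}$.

\emph{Step 3: Trees.} Let $x\in G'$. For each $c$, consider those $s$ with $(x,s)\in\cS_\nu$ for which $\cT(x,s)\cap\cT_c$ has exactly one element. By monotonicity, they form an interval of integers, and that element $t_c(x)$ does not depend on $s$. These intervals cover the fiber of $\cS_\nu$ over $x$. Shrink them, by a fixed rule, to disjoint and possibly empty intervals with the same union. Then remove the $L$ smallest and the $L$ largest members of each interval.

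For each $x$, we have removed $O(\ell^3)$ values of $s$. By Lemma~\ref{Lsingle}, the removed points contribute a vector of norm $O(\ell^3(\nu+1)^{1/2}2^{-\nu/2})$.

Now fix $c$. For $t\in\cT_c$, let $\cS^t$ be the set of all $(x,s)$ such that $t_c(x)=t$ and $s$ lies in what remains of the $c$-th interval. Let $E_t$ be its base, and put $X_t=X(\cS^t)$. The sets $E_t$ are pairwise disjoint. It suffices to prove that
\begin{equation}\label{goal}
\Bigl\|\sum_{t\in\cT_c}X_t\Bigr\|^2\lesssim2^{-\nu}.
\end{equation}

Let $(x,s)\in\cS^t$. From $t\in\cT(x,s-L)$ we get $2^{-s}\le K^{-2}|I_t|$ and $|N(x)-\xi_t|\le2^s$. Thus $\cS^t$ is a tree with top $(I_t,\xi_t)$. Since $x\notin Z_\nu$ and $K\ge4$,
\begin{equation}\label{inner}
B(x,4\cdot2^{-s})\subseteq I_t .
\end{equation}
Furthermore, $\cT(x,s+L)\cap\cT_c=\{t\}$. This implies
\begin{equation}\label{sep}
|\xi_{t'}-\xi_t|\ge2^{s+L}\qquad\text{if }t'\in\cT_c\setminus\{t\},\ x\in I_{t'},\text{ and }|I_{t'}|\ge2^{-s}.
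\end{equation}

\emph{Step 4: Almost orthogonality.} If $I_t\cap I_{t'}=\emptyset$, then $\ip{X_t}{X_{t'}}=0$ by \eqref{inner}. Let $t\ne t'$, $I_{t'}\subseteq I_t$, and $\cS^{t'}\ne\emptyset$. Apply \eqref{sep} to $(x',s')\in\cS^{t'}$, with $t$ and $t'$ interchanged. It shows that $\xi_t\neq\xi_{t'}$ and that
\[
r:=2^L/|\xi_t-\xi_{t'}|\le2^{-s'}\le|I_{t'}|.
\]
Together with \eqref{inner}, this is condition (i) of Proposition~\ref{Ptwo}.

Suppose that $(x,s)\in\cS^t$, that $2^{-s}<r$, and that $B(x,2^{-s})$ meets $B(x',2^{-s'})$. Then $|x-x'|<2^{1-s'}$, so $x\in I_{t'}$ by \eqref{inner}. Now \eqref{sep} gives $2^{-s}\ge r$, a contradiction. Hence (ii) holds as well, and
\[
|\ip{X_t}{X_{t'}}|\lesssim2^{-L}\Bigl(|I_{t'}|+\int_{E_{t'}}\cM X_t\,dx\Bigr).
\]
We sum over $t'$, using \eqref{pack} and the disjointness of the $E_{t'}$. By Remark~\ref{Rmax} and Proposition~\ref{Ptree}, the result is $O(2^{\nu-L}|I_t|)$. Since $\sum_t|I_t|\le2^\nu$ and $L\ge3\nu$, we arrive at
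\[
\Bigl\|\sum_tX_t\Bigr\|^2\lesssim\sum_t\bigl(4^{-\nu}+2^{\nu-L}\bigr)|I_t|\lesssim2^{-\nu}.
\]
This is \eqref{goal}.
\end{proof}

\begin{prop}\label{Pmax}
Let $\ab=[0,\frac12]$. There is a constant $C=C(q,\kappa)$ such that, for all $F\in L^2(\sigma)$ and all integers $m\ge2$,
\[
\Bigl|\Bigl\{x\in\cR_\kappa:\sup_n|\sigma'(x)^{1/2}(S_nF)(x)|>Cm^32^m\|F\|\Bigr\}\Bigr|\le9\cdot2^{-m}.
\]
\end{prop}

\begin{proof}
We may assume $\|F\|=1$. Put $f=W^{1/2}F$ and
\[
V_{n,S}(x)=\sum_{j=0}^nv_j(x)\int\bigl[1-\eta(2^{S+1}(x-y))\bigr]u_j(y)^*f(y)\,\tau(dy).
\]
Choose $N$ and $g$ such that $g(x)^*V_{N(x),S}(x)=\max_{n\le N_0}|V_{n,S}(x)|$. Since $|x-y|\le\frac12$, the sum of the $\psi_s(x-y)$ telescopes to the expression in brackets. So this maximum equals $\sum_{s=0}^S\ip{f}{k_{x,s}}$.

Let $Z=\bigcup_\nu Z_\nu$. Then $|Z|\le8\cdot2^{-m}$. By Remark~\ref{Rlevels} and Proposition~\ref{Plevel},
\[
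\int_{G\setminus Z}\max_{n\le N_0}|V_{n,S}|\,dx\lesssim\sum_{\nu\ge0}(\nu+m)^3(\nu+1)^{1/2}2^{-\nu/2}\lesssim m^3 .
\]
Chebyshev's inequality gives the asserted bound for $\max_{n\le N_0}|V_{n,S}|$, uniformly in $S$ and $N_0$. Because $\lambda_j(\{x\})=0$ for $x\in G$, the vector $V_{n,S}(x)$ tends to \eqref{partial} as $S\to\infty$. Use Fatou's lemma, and then let $N_0\to\infty$.
\end{proof}

We come to our main result.

\begin{thm}\label{main}
Let $\sigma$ be an arbitrary non-negative Hermitian $q\times q$ measure on $\ab$, and let $F\in L^2(\sigma)$. Then, for almost every regular point $x$,
\[
\lim_{n\to\infty}\sigma'(x)^{1/2}\bigl[(S_nF)(x)-F(x)\bigr]=0 .
\]
\end{thm}

\begin{proof}
Let $p$ be a vector polynomial. For large $n$, we have $\sigma'^{1/2}S_np=\sigma'^{1/2}p$ almost everywhere. Therefore, almost everywhere,
\[
\limsup_n|\sigma'^{1/2}(S_nF-F)|\le\sup_n|\sigma'^{1/2}S_n(F-p)|+|\sigma'^{1/2}(F-p)|.
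\]
Let $p\to F$ in $L^2(\sigma)$. By Proposition~\ref{Pmax} and \eqref{acpart}, the right-hand side tends to zero in measure on each $\cR_\kappa$.
\end{proof}

\section{The case of bounded orthonormal matrix polynomials}\label{S6}

In this section all $H_n$ are assumed to be invertible. Then no non-zero polynomial has norm zero, and \eqref{rec} holds identically. It is known that boundedness of \emph{all} solutions of the recurrence controls the resolvent (compare \cite{Sim96}). We have only one solution at our disposal, and will use its derivative in place of a second one.

\begin{prop}\label{Preg}
Almost every $x\in\ab$ with $\sup_n\|P_n(x)\|<\infty$ is regular and has $\det\sigma'(x)\ne0$.
\end{prop}

\begin{proof}
It suffices to consider a compact set $E$ of positive measure on which the $P_n$ are uniformly bounded. Let $\omega$ be the equilibrium measure of $E$ and let
\[
\Gamma(z)=\int\log|z-t|\,\omega(dt)-\log\operatorname{cap}E .
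\]
Then $\Gamma\ge0$ on $\C$ and $\Gamma=0$ on $E$ outside a polar set. The Bernstein--Walsh inequality gives $\|P_n(z)\|\le Ce^{n\Gamma(z)}$ on $\C$ (see \cite{Ran}). For almost every $x\in E$, we have $\Gamma(x)=0$ and $(\omega+\tau)(B(x,r))\lesssim r$ for all $r>0$, and $\sigma'(x)$ is the symmetric derivative of $\sigma$ at $x$. Fix such an $x$. In this proof, constants may depend on $x$.

\emph{Step 1: The derivative.} For $w\in\C$,
\[
\Gamma(x+w)\le\Gamma(x+w)+\Gamma(x-w)-2\Gamma(x)\le\int\log\Bigl(1+\frac{|w|^2}{(x-t)^2}\Bigr)\omega(dt)\lesssim|w|.
\]
Hence $\|P_n(z)\|\lesssim1$ for $|z-x|\le1/(n+1)$. Cauchy's estimate gives $\|P_n'(x)\|\lesssim n+1$. It also follows that $\lambda_n(B(x,r))\lesssim r$ for $r\le1/(n+1)$. The same bound is trivial for $r\ge1$.

\emph{Step 2: The Christoffel function.} Put $K_n=\sum_{j\le n}P_j(x)P_j(x)^*$. Let $m$ be the odd one of the numbers $n$ and $n+1$, let $T_m$ be the Chebyshev polynomial, and put
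\[
p(y)=\frac{T_m(y-x)}{T_m'(0)(y-x)}.
\]
Then $\deg p\le n$, $p(x)=1$, and $|p(y)|\lesssim(1+m|y-x|)^{-1}$ on $[0,\frac12]$. Expanding $pe$ in the $P_j$, we obtain for each unit vector $e\in\C^q$
\[
1\le(e^*K_ne)\int|p|^2\,e^*\sigma(dy)e .
\]
The integral is $O(1/(n+1))$, uniformly in $e$. Thus $\|K_n^{-1}\|\lesssim1/(n+1)$. If $\sigma'(x)e=0$, the integral is even $o(1/n)$, which contradicts $\|K_n\|\lesssim n+1$. So $\sigma'(x)$ is invertible.

\emph{Step 3: Wronskians.} Put
\[
\mathbf P_j=[P_j,P_{j+1}],\qquad
\Omega_j=\begin{bmatrix}0&-A_j^*\\A_j&0\end{bmatrix},\qquad
\mathbf T=\begin{bmatrix}\mathbf P_n(x)\\ \mathbf P_n'(x)/(n+1)\end{bmatrix}.
\]
From \eqref{rec} we get $\mathbf P_n(y)\Omega_n\mathbf P_n(y')^*=(y-y')\sum_{j\le n}P_j(y)P_j(y')^*$ for real $y,y'$. Differentiation gives
\[
\mathbf T\Omega_n\mathbf T^*=\begin{bmatrix}0&-K_n/(n+1)\\K_n/(n+1)&Y\end{bmatrix},
\]
where $\mathbf T$, and hence $Y$, is bounded uniformly in $n$. By Step 2, the matrix $(\mathbf T\Omega_n)^{-1}=\mathbf T^*(\mathbf T\Omega_n\mathbf T^*)^{-1}$ exists and is bounded uniformly in $n$.

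Let $1/(n+1)<r<1$, put $z=x+ir$, and let $e$ be a unit vector. Put $f=(J-z)^{-1}u_ne$ and $f_j=\int u_j^*f\,d\tau$. For $j>n$,
\[
A_j^*f_{j+1}+B_jf_j+A_{j-1}f_{j-1}=zf_j .
\]
By \eqref{rec}, the polynomials $w_j(y)=\mathbf P_j(y)\Omega_j\col(f_j,f_{j+1})$ therefore satisfy
\[
w_j(y)-w_{j-1}(y)=(y-z)P_j(y)f_j\qquad(j>n).
\]
Let $L=\lceil1/r\rceil\le n+1$. Choose $j$ with $n\le j<n+L$ and $|f_j|^2+|f_{j+1}|^2\le2\|f\|^2/L$. Sum the last identity, and its derivative, from $n+1$ to $j$ at $y=x$. By Step 1 and the Cauchy--Schwarz inequality,
\[
|w_n(x)|\lesssim r^{1/2}\|f\|,\qquad|w_n'(x)|\lesssim(n+1)r^{1/2}\|f\|.
\]
Since $\mathbf T\Omega_n\col(f_n,f_{n+1})=\col(w_n(x),w_n'(x)/(n+1))$, we conclude that $|f_n|\lesssim r^{1/2}\|f\|$. On the other hand, $r\|f\|^2=\operatorname{Im}(e^*f_n)$. Hence $r\|f\|^2\lesssim1$, and
\[
\int_{B(x,r)}|u_ne|^2\,d\tau\le2r^2\|f\|^2\lesssim r .
\]
Summing over an orthonormal basis of $\C^q$, we see that $x$ is regular.
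\end{proof}

\begin{thm}\label{bounded}
Let $\sigma$ be a non-negative Hermitian $q\times q$ measure on $\ab$ such that all $H_n$ are invertible, and let $F\in L^2(\sigma)$. Then $(S_nF)(x)\to F(x)$ for almost every $x\in\ab$ with $\sup_n\|P_n(x)\|<\infty$.
\end{thm}

\begin{proof}
Combine Theorem~\ref{main} and Proposition~\ref{Preg}.
\end{proof}

\begin{rem}
The set on which the polynomials are bounded need not contain an interval, and the recurrence coefficients need not converge. For instance, Theorem~\ref{bounded} applies almost everywhere on the absolutely continuous spectrum of half-line discrete Schr\"odinger operators with analytic one-frequency quasi-periodic potentials, where the solutions are bounded by \cite{AFK}.
\end{rem}

\section{Measures with square summable canonical moments}\label{S7}

Now let $q=1$, and let $\sigma$ be a probability measure on $\ab$ with infinite support and canonical moments $p_1,p_2,\dots$. The parameters $e_j$, $j\geq1$, of \cite{FKM1} are $p_j$ or $1-p_j$, according to the parity of $j$. The arcsine distribution has $p_j=\frac12$ for all $j$.

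We recall some facts from \cite[Chapter~9]{DS} and \cite[Sections~2.3 and~13.1]{Sim}. Normalize $\ab=[-2,2]$. Then $\sigma$ is the image under $z\mapsto z+1/z$ of a symmetric measure on the unit circle, whose Verblunsky coefficients are $\gamma_{j-1}=2p_j-1$. Its orthonormal polynomials $\phi_n$ satisfy, for $n\geq1$ and the usual normalization of $P_n$,
\begin{equation}\label{szmap}
P_n(z+1/z)=[2(1-\gamma_{2n-1})]^{-1/2}\bigl(z^{-n}\phi_{2n}(z)+z^n\phi_{2n}(1/z)\bigr).
\end{equation}
By Szeg\H o's theorem,
\begin{equation}\label{szcond}
\sum_{j\ge1}\Bigl(p_j-\frac12\Bigr)^2<\infty\iff\int_\alpha^\beta\frac{\log\sigma'(x)}{\sqrt{(x-\alpha)(\beta-x)}}\,dx>-\infty .
\end{equation}

For $w\in\C$, write $\mathbf X(w)=\left[\begin{smallmatrix}0&\bar w\\w&0\end{smallmatrix}\right]$. We use the following consequence of the main theorem of Poltoratski \cite{Polt}, which is stated in the introduction of that paper.

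\begin{thm}[Poltoratski]\label{polt}
Let $V\in L^2(0,\infty)$ be real. For almost every $\theta\in\R$, the solution of $U'(t)=\mathbf X(V(t)e^{i\theta t})U(t)$, $U(0)=I_2$, is bounded on $[0,\infty)$.
\end{thm}

\begin{thm}\label{szego}
Let $q=1$ and suppose that the equivalent conditions \eqref{szcond} hold. Then, for every $F\in L^2(\sigma)$, we have $(S_nF)(x)\to F(x)$ for almost every $x\in\ab$.
\end{thm}

\begin{proof}
By Theorem~\ref{bounded} and \eqref{szmap}, it suffices to show that $\phi_n(e^{i\theta})$ is bounded in $n$ for almost every $\theta\in(-\pi,\pi)$. We deduce this from Theorem~\ref{polt} by a transformation of Harris--Lutz type \cite{HL}.

Put $c_k=-\gamma_{k-1}$ and $\Phi_k=\col(e^{-ik\theta}\phi_k(e^{i\theta}),\phi_k^*(e^{i\theta}))$, where $\phi_k^*$ is the reversed polynomial. The Szeg\H o recursion reads
\[
\Phi_k=(1-c_k^2)^{-1/2}\bigl[I_2+\mathbf X(c_ke^{ik\theta})\bigr]\Phi_{k-1}.
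\]
Choose a real Schwartz function $b$ with $\int b(t)e^{i\theta t}\,dt=1$ for $|\theta|\le\pi$. Put
\[
V(t)=\sum_{j\ge1}c_jb(t-j),\qquad\mu_k=\sum_{j\ge1}\frac{|c_j|}{(1+|k-j|)^2}.
\]
Then $(\mu_k)\in\ell^2$, $\mu_{k-1}=O(\mu_k)$, and $V=O(\mu_k)$ on $[k-\frac12,k+\frac12]$. In particular, $V\in L^2(0,\infty)$. Fix $\theta\in(-\pi,\pi)$ for which $U$ is bounded. By the choice of $b$,
\[
h_k:=\int_{-\infty}^{k+1/2}V(t)e^{i\theta t}\,dt-\sum_{j=1}^kc_je^{ij\theta}=O(\mu_k).
\]
Integration of the differential equation gives
\[
U(k+\tfrac12)=\bigl[I_2+\mathbf X(c_ke^{ik\theta}+h_k-h_{k-1})+O(\mu_k^2)\bigr]U(k-\tfrac12).
\]
Put $Z_k=[I_2-\mathbf X(h_k)]U(k+\frac12)$. Since $\det U=1$, both $Z_k$ and $Z_k^{-1}$ are bounded for large $k$, and
\[
Z_k=\bigl[I_2+\mathbf X(c_ke^{ik\theta})+O(\mu_k^2)\bigr]Z_{k-1}.
\]
Hence $Z_k^{-1}\Phi_k=[I_2+O(\mu_k^2)]Z_{k-1}^{-1}\Phi_{k-1}$. As $\sum\mu_k^2<\infty$, the sequence $(\Phi_k)$ is bounded.
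\end{proof}

\begin{rem}
For $q>1$, Theorem~\ref{bounded} reduces the analogue of Theorem~\ref{szego} to the boundedness of the $P_n$ almost everywhere, which is not proved here. Our results make no assertion about points that are not regular, nor about convergence with respect to the singular part of $\sigma$.
\end{rem}

\appendix
\section{Some facts from real analysis}\label{SA}

Let $M$ be the Hardy--Littlewood maximal operator and $H^*$ the maximal truncated Hilbert transform. Both are bounded on $L^2(\R)$, and $M$ maps finite measures into weak $L^1$. For these facts and for Whitney decompositions, see \cite{Ste}.

\begin{rem}\label{Rmax}
For $f\in\cH$, we have $(\cM f)^2\lesssim M(|f|^2\tau)$. Hence $|\{\cM f>t\}|\lesssim t^{-2}\|f\|^2$. Integration in $t$ gives $\int_I\cM f\,dx\lesssim|I|^{1/2}\|f\|$ for every interval $I$.
\end{rem}

The following lemma is proved by the classical device of Marcinkiewicz integrals.

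\begin{lem}\label{Ltwo}
Let $\cR_\kappa\neq\emptyset$, $n\ge0$, and $f\in\cH$, and let $\rho$ be the $\C^q$-valued measure $u_n^*f\,d\tau$. There is a function $\Psi\ge0$ with $\|\Psi\|_{L^2(\R)}\lesssim\|f\|$ such that
\[
\Bigl|\sum_{s=a}^b(\varphi_s*\rho)(x)\Bigr|\lesssim\Psi(x')
\]
whenever $0\le a\le b$, $x\in\cR_\kappa$, and $|x-x'|\le2^{-b}$.
\end{lem}

\begin{proof}
Decompose $\R\setminus\cR_\kappa$ into disjoint intervals $Q$, with centers $y_Q$, such that $|Q|\le\dist(Q,\cR_\kappa)\le4|Q|$. Then $\lambda_n(Q)\lesssim|Q|$, and so $|\rho|(Q)^2\lesssim|Q|\int_Q|f|^2\,d\tau$. By Remark~\ref{Rreg}, the restriction of $\rho$ to $\cR_\kappa$ has a Lebesgue density $h_0$ with $\|h_0\|_{L^2}\lesssim\|f\|$. Thus the functions
\[
h=h_0+\sum_Q\frac{\rho(Q)}{|Q|}1_Q\qquad\text{and}\qquad\tilde h=\sum_Q\frac{|\rho|(Q)}{|Q|}1_Q
\]
have $L^2(\R)$-norm $O(\|f\|)$.

The measure $\rho-h\,dy$ vanishes on $\cR_\kappa$ and has total mass zero on each $Q$. An interval $Q$ contributes to $\varphi_s*(\rho-h\,dy)(x)$ only if $|Q|\le\dist(x,Q)\le2^{-s}$. Its contribution is then $O(4^s|Q|\,|\rho|(Q))$. Summing over $s\le b$, we get
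\[
\sum_{s=a}^b|\varphi_s*(\rho-h\,dy)(x)|\lesssim\sum_Q\frac{|Q|\,|\rho|(Q)}{(|Q|+|x'-y_Q|)^2}=:\Psi_1(x').
\]
For every $w\ge0$,
\[
\int\Psi_1w\,dx\lesssim\sum_Q|\rho|(Q)\inf_QMw\le\int\tilde h\,Mw\,dx .
\]
Hence $\|\Psi_1\|_{L^2}\lesssim\|f\|$.

Finally, $|\varphi_s*h(x)-\varphi_s*h(x')|\lesssim2^{s-b}Mh(x')$ for $s\le b$. Since $\sum_{s=a}^b\varphi_s(t)=[\eta(2^at)-\eta(2^{b+1}t)]/t$, we also have
\[
\Bigl|\sum_{s=a}^b\varphi_s*h(x')\Bigr|\lesssim H^*h(x')+Mh(x').
\]
So we can take $\Psi=\Psi_1+H^*h+Mh$.
\end{proof}

\end{document}
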